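\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\newtheorem{theor}{Theorem}
\newtheorem{propo}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Ec}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Einstein relation and singular response]{Einstein relation and singular nonlinear response on supercritical percolation clusters}
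\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a random walk among i.i.d.\ conductances on $\Z^d$, $d\ge2$, driven by a constant force of strength $\lambda$. The conductances may vanish, provided that the open bonds are supercritical. We prove the Einstein relation, in particular for the biased random walk on the infinite Bernoulli cluster, and we show that the speed increases for small $\lambda$. Both facts come from an expansion of the velocity up to and including its first singular term. This term has order $\lambda^{d+1}$, with a logarithm in even dimensions, and its coefficient is given by the covariance of the homogenization commutator. The proof writes the mean acceleration as a covariance, computes it by a two-scale expansion of vertical derivatives, and reaches infinite times by a renewal argument.
\end{abstract}

\maketitle
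\tableofcontents

\section{Introduction}

This article applies the theory of fluctuations in stochastic homogenization to a question of transport out of equilibrium: how does the velocity of a particle in a random medium depend on a weak driving force?

Let $d\ge2$, and let $(a_b)$ be i.i.d.\ conductances on the bonds of $\Z^d$ such that, for some $\kappa>0$,
\begin{equation}\label{ass}
a_b\in\{0\}\cup[\kappa,1],\qquad \Pm[a_b>0]>p_c(\Z^d).
\end{equation}
Let $\Cc$ be the infinite cluster of open bonds, those with $a_b>0$. Given a unit vector $\ell$ and $\la\ge0$, let $X_t$ be the walk with generator
\begin{equation}\label{gen}
L_\la f(x):=\sum_{y\sim x}a_{xy}\,e^{\la\ell\cdot(y-x)}\big(f(y)-f(x)\big),
\end{equation}
started at $0\in\Cc$, and let $J_t$ count its jumps. For $a_b\in\{0,1\}$, the jump chain is the biased random walk on the percolation cluster of Berger, Gantert, and Peres~\cite{BGP} and Sznitman~\cite{Sz}. That walk is ballistic for a weak force, while traps bring its speed to zero for a strong one (see also~\cite{FH}). The velocities in continuous and in discrete time are
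\[v_0(\la):=\lim_{t\uparrow\infty}X_t/t,\qquad v_1(\la):=\lim_{t\uparrow\infty}X_t/J_t.\]
For $\la=0$ the two walks are diffusive, with covariances $\sigma_0^2\operatorname{Id}$ and $\sigma_1^2\operatorname{Id}$. The \emph{Einstein relation} is the prediction that
\begin{equation}\label{ER}
\lim_{\la\downarrow0}v_j(\la)/\la=\sigma_j^2\,\ell.
\end{equation}
We prove~\eqref{ER} under~\eqref{ass}, and we determine how the response departs from linearity.

Our starting point is the theory of Duerinckx, Gloria, and Otto~\cite{DGO1,DGO2}. They showed that large-scale fluctuations of solutions are driven by one stationary field, the homogenization commutator $\Xi=(a-\bar a)\nabla\psi$, where $\psi$ denotes the harmonic coordinates and $\bar a$ the effective conductivity. The mechanism is seen on vertical derivatives. If $a_b$ is replaced by $a_b'$, and $\psi$ by $\psi'$, then up to divergence terms the commutator changes only at $b$, by
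\begin{equation}\label{Tintro}
(a_b-a_b')\,\nabla_b\psi\otimes\nabla_b\psi'.
\end{equation}
The vertical derivative of an averaged solution is this same local quantity times deterministic factors. Thus the two-scale expansion, although too coarse to capture the fluctuations of a solution, is accurate enough for its vertical derivative.

The velocity is deterministic, so a theory of fluctuations does not apply to it directly. Three observations make the link.
\begin{enumerate}[(I)]
\item The mean acceleration at time $2t$ is exactly the covariance of two random fields, both slowly varying on the scale $\sqrt t$. One is the expected drift after time $t$. The other is the time derivative of the density of the environment seen from the particle.
\item The vertical derivatives of both fields have two-scale expansions in terms of~\eqref{Tintro} and of the change in the mass of the cluster. This gives the acceleration up to times slightly larger than $\la^{-2}$.
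\item Later times are negligible to every order in $\la$. Indeed, the walk regenerates after a time $\la^{-2-o(1)}$, and this can be proved by energy estimates that need no uniform ellipticity.
\end{enumerate}
Integrating the acceleration in time then gives a polynomial in $\la$, produced by short times, and one singular term, produced by the long-time tail.

We end with a discussion of earlier work. Lebowitz and Rost~\cite{LR} proved a weak form of~\eqref{ER} in which time is tied to $\la^{-2}$. The relation for the true velocity is due, in uniformly elliptic media, to Komorowski and Olla~\cite{KO}, Gantert, Mathieu, and Piatnitski~\cite{GMP}, and Gantert, Guo, and Nagel~\cite{GGN}. A preprint of Bou-Rabee and Xu, which we quote from memory and do not use, adds an algebraic rate in the setting of~\cite{GMP}. In the presence of traps, \eqref{ER} is known on Galton--Watson trees~\cite{BHOZ} and on a percolated ladder~\cite{GMM}. To our knowledge, both~\eqref{ER} and the monotonicity of the speed at small bias were open on the cluster of $\Z^d$; see the survey~\cite{BAF}, and~\cite{BGN} for monotonicity questions among elliptic conductances. In physics, long-time tails in random media were predicted by mode-coupling theory~\cite{EMDB}, and Leitmann and Franosch~\cite{LF} found a term $\la^3\log\la$ for the planar lattice Lorentz gas to first order in the density of obstacles. We know of no earlier proof of such a singularity at fixed disorder in dimension $d\ge2$.

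Besides~\cite{DGO1,DGO2}, the proof borrows the following ideas. The commutator was also introduced in~\cite{AKM}. Semigroup decay by sensitivity estimates comes from~\cite{GNO}, and covariances were computed from two-scale expansions of Green's functions in~\cite{MO,GuM}. We use the regeneration scheme of~\cite{SZ}, the spectral approach to traps of~\cite{Sz}, and an extrapolation in the Laplace variable in the spirit of~\cite{GlM}.

\section{Main results and structure of the proof}

\subsection{Notation and statement of the main results}
Constants depend on $d$, on the law of $a_b$, and on the exponents fixed in each statement. Bonds are oriented as $b=(x,y)$ with $y=x+e_k$, and we set
\[\nabla_bf:=f(y)-f(x),\qquad \nabla^\la_bf:=e^{-\la\ell\cdot(y-x)}f(y)-e^{\la\ell\cdot(y-x)}f(x),\]
so that $\sum_xh\,L_\la f=-\sum_ba_b\nabla_b^\la h\,\nabla_bf$. The jump rate is $\pi_\la(x):=\sum_{y\sim x}a_{xy}e^{\la\ell\cdot(y-x)}$. The two walks carry the masses
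\[m_0:=m:=\mathbf 1_\Cc,\qquad m_1:=m\,\pi_0,\qquad\theta_j:=\E[m_j],\qquad\theta:=\theta_0.\]
The harmonic coordinates $\psi:\Cc\to\R^d$ and the constant $\bar a>0$ are recalled in Lemma~\ref{lem:hom}. One has $\sigma_j^2=2\bar a/\theta_j$, and we put $D:=\bar a/\theta$.

Given a bond $b$, a prime indicates that $a_b$ has been replaced by an independent copy $a_b'$, and $\Delta_bF:=F-F'$. Define
\[T^b:=(a_b-a_b')\,\nabla_b\psi\otimes\nabla_b\psi',\qquad M_j^b:=\sum_x\Delta_bm_j(x),\]
with $T^b:=0$ unless both ends of $b$ lie in $\Cc\cap\Cc'$. Let $a^s$ be obtained from $a$ by resampling each bond other than $b$ independently with probability $s$. For stationary families $F^b,G^b$ of functions of $(a,a_b')$, set
\begin{equation}\label{bracket}
[F,G]:=\frac12\sum_{b=(0,e_1),\dots,(0,e_d)}\int_0^1\E\big[F^b(a,a_b')\,G^b(a^s,a_b')\big]\,ds.
\end{equation}
The tensor $[T,T]$ is the counterpart here of the limiting covariance of the commutator in~\cite{DGO1}; we only use its definition~\eqref{bracket}. We need the vectors $Q_1,Q_2\in\R^d$ and the numbers $S_0,S_1$ given by
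\[\eta\cdot Q_1:=\sum_{i=1}^d[e_i\cdot T\eta,\,e_i\cdot T\ell],\qquad\eta\cdot Q_2:=[\ell\cdot T\eta,\,\ell\cdot T\ell],\qquad S_j:=[M_j,\,\ell\cdot T\ell].\]

To treat both velocities at once, fix $|\eta|\le1$ and $\beta\in\{0,1\}$, and let
\[Y_t:=\eta\cdot X_t+\beta\la J_t,\qquad V(\la):=\lim_{t\uparrow\infty}Y_t/t,\qquad\gamma:=(2\bar a\,\eta\cdot\ell+\beta\theta_1)/\theta.\]
Let $\bP$ be the joint law of the environment and of the walk started at $0$, and let $\bP_0:=\bP[\,\cdot\,|\,0\in\Cc]$. With $P_t:=e^{tL_\la}$ and $g:=L_\la(\eta\cdot x)+\beta\la\pi_\la$, the mean velocity at time $t$ is
\[c(t,\la):=\partial_t\bE_0[Y_t]=\theta^{-1}\E[m\,P_tg].\]
It extends to an entire function of $\la$, which is odd by the symmetry $x\mapsto-x$. Our first result describes its relaxation.

\begin{propo}[Long-time tail]\label{prop:tail}
There exist $\alpha,\delta>0$ such that, for all $t\ge1$ and all complex $\la$ with
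\begin{equation}\label{range}
|\re\la|\le t^{\delta-\frac12},\qquad|\im\la|\le t^{-\frac12},
\end{equation}
we have $|\partial_tc(t,\la)-\Phi(t,\la)|\lesssim t^{-\frac{d+3}2-\alpha}$, where
\[\Phi(t,\la):=-\frac{2\la}{\theta^2}\Big(\frac{\eta\cdot Q_1}{2Dt}+\la^2\big(\eta\cdot Q_2+\beta S_1-\gamma S_0\big)\Big)\frac{e^{-D\la^2t}}{(4\pi Dt)^{d/2}}.\]
\end{propo}

The main result is the following expansion. Its singular term is expressed by
\[\Lambda_d(\la):=\frac{\la^d}{(4\pi)^{d/2}}\times\begin{cases}\Gamma(1-\frac d2)&:\ d\text{ odd},\\[1mm] \frac{2(-1)^{d/2-1}}{(d/2-1)!}\log\frac1\la&:\ d\text{ even}.\end{cases}\]

\begin{theor}[Nonlinear response]\label{th:main}
Assume~\eqref{ass}, and let $\ell$ be a unit vector. There exist $\alpha>0$ and vectors $c_{j,k}$ such that, for $j=0,1$, as $\la\downarrow0$,
\begin{equation}\label{main}
v_j(\la)=\sigma_j^2\la\Big(\ell+\sum_{1\le k\le d/2}c_{j,k}\la^{2k}+K_j\Lambda_d(\la)+O(\la^{d+\alpha})\Big),
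\end{equation}
where
\[K_j:=\frac{2S_j}{\bar a\,\theta_j}\,\ell-\frac1{\bar a^2}\Big(Q_2-\frac1dQ_1\Big).\]
If $a_b$ is almost surely positive and is not deterministic, and if $\ell=e_1$, then $\ell\cdot K_0<0$.
\end{theor}

\begin{rem}\mbox{}
\begin{itemize}
\item The error in~\eqref{ER} is $O(\la^2)$ for $d\ge3$ and $O(\la^2\log\frac1\la)$ for $d=2$.
\item In the situation of the last assertion, the odd function $v_0$ is not of class $C^{d+1}$ at the origin, however weak the disorder. In particular, the logarithm in dimension two cannot be removed.
\item In the other cases the formula for $K_j$ holds, but we do not claim that $K_j\ne0$, since its two terms may compete.
\end{itemize}
\end{rem}

The leading term of~\eqref{main} can also be differentiated.

\begin{cor}[Einstein relation and monotonicity]\label{cor}
Assume~\eqref{ass}. There exists $\la_0>0$ such that $v_j\in C^1([0,\la_0])$, $v_j'(0)=\sigma_j^2\ell$, and $\ell\cdot v_j$ is strictly increasing on $[0,\la_0]$, for $j=0,1$.
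\end{cor}

\subsection{Structure of the proof}
We rely on three groups of known results, none of which involves a force. The first concerns the geometry of the cluster. Let $[z]$ be a point of $\Cc$ nearest to $z\in\Z^d$, and let $\Gamma_z$ be a shortest open path from $[z]$ to $[z+e_1]$. Ties are broken in a translation-covariant way.

\begin{lem}[\cite{AP,Gr}]\label{lem:geo}
The distance $|[z]-z|$, the length of $\Gamma_z$, and the diameter of the cluster of $z$ on the event that it is finite, have exponential tails.
\end{lem}

The second is homogenization on the cluster. Item~(a) is classical~\cite{BB,MP}, except for the moment bound, which is~\cite[Theorem~1]{Da}. Item~(b) is the case of degree zero in~\cite[Theorem~2]{AD}. Item~(c) goes back to~\cite{Ba} and is contained, under~\eqref{ass}, in~\cite[Theorem~1]{DG}. We write $p_s(x,y)$ for the kernel of $P_s$, and $p^0_s$ when $\la=0$.

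\begin{lem}\label{lem:hom}
There is a stationary field $r_*\ge1$, with all moments finite, such that the following hold.
\begin{enumerate}[(a)]
\item There is $\psi(x)=x+\phi(x)$ on $\Cc$, with stationary increments and $L_0\psi=0$, such that for all $p<\infty$,
\[\big\|m(x)m(y)(\phi(x)-\phi(y))\big\|_{L^p(\Pm)}\lesssim\log(2+|x-y|).\]
With $\psi_y:=\psi(y)-\psi(0)$, and for some $\bar a>0$,
\[\E\Big[m(0)\sum_{y\sim0}a_{0y}\,\psi_y\otimes\psi_y\Big]=\E\Big[m(0)\sum_{y\sim0}a_{0y}\,y\otimes\psi_y\Big]=2\bar a\operatorname{Id}.\]
\item If $L_0f=0$ in $\Cc\cap B_R(x)$ and $r_*(x)\le r\le R/2$, then
\[\inf_{k\in\mathbb C}\ r^{-d}\sum_{\Cc\cap B_r(x)}|f-k|^2\lesssim(r/R)^2\sup_{\Cc\cap B_R(x)}|f|^2.\]
\item For $x\in\Cc$ and $s\ge r_*(x)^2$, we have $p_s^0(x,x)\lesssim s^{-d/2}$.
\end{enumerate}
\end{lem}

The third is the sensitivity calculus for product measures. The identity below is a form of Chatterjee's formula. It follows by differentiating in $s$ the correlation of $F$ with $G$ evaluated after each bond has been resampled with probability $s$.

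\begin{lem}[\cite{BBLM,Ch}]\label{lem:ES}
For centered $F,G\in L^2(\Pm)$ with $\sum_b\E[|\Delta_bF|^2+|\Delta_bG|^2]<\infty$, and for $2\le p<\infty$,
\[\|F\|_{L^p}^2\lesssim\sum_b\|\Delta_bF\|_{L^p}^2,\qquad\E[FG]=\frac12\sum_b\int_0^1\E\big[\Delta_bF(a,a_b')\,\Delta_bG(a^s,a_b')\big]\,ds.\]
\end{lem}

For Proposition~\ref{prop:tail} we may lose small powers of $t$, and we use the following convention. Let $t$ be large and let $\la$ satisfy~\eqref{range}. We write $F\prec G$, or $F=O_\prec(G)$, if there is a constant $C$ \emph{independent of $\delta$} such that, for every $K$ and all large $t$,
\[\Pm\big[|F|>t^{C\delta}G+t^{-K}\big]\le t^{-K},\]
uniformly in $\la$, in the sites, and in the times $s\le t$. For instance $|\la|\prec t^{-1/2}$. We set $\br s:=1+s$, and $\chi_s$ is the indicator of a ball of radius $t^{C\delta}\br s^{1/2}$. The letter $\alpha$ denotes positive exponents independent of $\delta$, which may decrease from line to line, and $\delta$ is taken small compared with them.

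By~\eqref{det} below, all our spatial sums can be restricted to balls of polynomial radius. A union bound then makes the estimates simultaneous in space, and also in time, as time derivatives are polynomially bounded. Since all moments involved are polynomially bounded, $\prec$ passes to moments. We anchor $\phi$ near the point under consideration, so that $|\phi|\prec1$.

Lemma~\ref{lem:hom} has the following consequences for the driven walk. Let
\[\bar p_t(y):=(4\pi Dt)^{-d/2}\exp\Big(\la\ell\cdot y-D\la^2t-\frac{|y|^2}{4Dt}\Big).\]

\begin{lem}[Heat kernel]\label{lem:heat}
Let $x,y\in\Cc$.
\begin{enumerate}[(i)]
\item For $s\le t$, fixed $j\ge0$, and $k\in\{0,1\}$,
\[|\nabla^k\partial_s^jp_s(x,y)|\prec\br s^{-j-\frac{d+k}2}\chi_s(x-y).\]
Here $\nabla$ acts on either variable. It is an increment between sites of $\Cc$ at distance at most $t^\delta$, or $\nabla^\la_b$ for a bond with both ends in $\Cc$.
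\item The density of $\Cc$ in a cube with side between $t^{1/8}$ and $t$ is $\theta+O_\prec(t^{-\alpha})$.
\item We have $\theta p_t(x,y)=\bar p_t(y-x)+O_\prec(t^{-\frac d2-\alpha})$. If $b$ starts at $y$ and ends in $\Cc$, then up to errors $O_\prec(t^{-\frac{d+1}2-\alpha})$,
\[\theta\nabla_b^\la p_t(x,\cdot)=\nabla_b\psi\cdot(\nabla-2\la\ell)\bar p_t(y-x),\qquad\theta\nabla_bp_t(\cdot,x)=-\nabla_b\psi\cdot\nabla\bar p_t(x-y).\]
\end{enumerate}
\end{lem}

We now define the two fields of observation~(I). Write $L:=L_\la$, let a star denote the transpose, and set
\[U(s):=P_s(\eta\cdot x)+\beta\la\int_0^sP_r\pi_\la\,dr,\qquad W(s):=t^{\frac12}P_s^*1,\]
\[u:=\partial_sU=P_sg,\qquad w:=\partial_sW.\]
Stationarity gives $\E[mF\,P_sG]=\E[m\,(P_s^*F)\,G]$ for stationary fields $F,G$. Hence $m(u-c)$ and $mw$ are centered, and
\begin{equation}\label{cov}
\theta\,t^{\frac12}(\partial_tc)(2t)=\E\big[m\,(u(t)-c(t))\,w(t)\big].
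\end{equation}
Their vertical derivatives are as follows, with $(A*B)(s):=\int_0^sA(s-r)B(r)\,dr$.

\begin{lem}[Representation formulas]\label{lem:rep}
Let $b$ be a bond and $x\in\Cc\cap\Cc'$.
\begin{enumerate}[(a)]
\item If $\Cc=\Cc'$, then
\begin{align*}
\Delta_bU(x)&=-(a_b-a_b')\,\nabla_b^\la p(x,\cdot)*\nabla_bU'+\beta\la\sum_{y\in b}p(x,y)*\Delta_b\pi_\la(y),\\
\Delta_bW(x)&=-(a_b-a_b')\,\nabla_bp(\cdot,x)*\nabla_b^\la W'.
\end{align*}
These vanish unless both ends of $b$ are in $\Cc$.
\item Otherwise, up to exchanging the two environments, $a_b=0<a_b'$, and $b$ joins a site $y\in\Cc$ to a finite cluster $\Fc=\Cc'\setminus\Cc$. Then
\begin{align*}
\Delta_bU(x)&=p(x,y)*\Big(\sum_{z\in\Fc}e^{2\la\ell\cdot(z-y)}(u'-\beta\la\pi_\la')(z)+\beta\la\,\Delta_b\pi_\la(y)\Big),\\
\Delta_bW(x)&=p(y,x)*\sum_{z\in\Fc}w'(z).
\end{align*}
\end{enumerate}
\end{lem}

Let us read these formulas informally. For large times, $\nabla_bU'$ should stabilize at $\eta\cdot\nabla_b\psi'$. The time derivative of the first convolution is then a multiple of $\nabla_b^\la p_t\,\nabla_b\psi'$, and Lemma~\ref{lem:heat}(iii) turns it into $T^b$ times a deterministic factor of size $t^{-(d+1)/2}$. About $t^{d/2}$ bonds contribute, so the fluctuations should have size $t^{-\nu_*}$, with
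\[\nu_*:=\tfrac12+\tfrac d4.\]
The next proposition makes this precise. We average over a centered cube $\square_s$ of side $\br s^{1/4}$ in order to damp the fluctuations of $m$:
\[I_s:=|\square_s|^{-1}\sum_{\square_s}m\,(u(s)-c(s)),\qquad I_s^*:=|\square_s|^{-1}\sum_{\square_s}m\,w(s).\]

\begin{prop}[Main estimates]\label{prop:est}\mbox{}
\begin{enumerate}[(i)]
\item On $\Cc$, for $s\le t$, we have $|u(s)-c(s)|+|w(s)|\prec\br s^{-\nu_*}$ and $|\nabla u(s)|+|\nabla w(s)|\prec\br s^{-\nu_*-\frac12}$.
\item For $t^{1/2}\le s\le t$, we have $c(s)=\gamma\la+O_\prec(t^{-3/4})$.
\item With $y$ the starting point of $b$, and $N^b:=\beta M_1^b-\gamma M_0^b$,
\begin{align*}
\Delta_bI_t&=-(\nabla-2\la\ell)\bar p_t(y)\cdot T^b\eta+\la\,\bar p_t(y)N^b+R_b,\\
\Delta_bI_t^*&=-2\la t^{\frac12}\,\nabla\bar p_t(-y)\cdot T^b\ell+R_b^*,
\end{align*}
where $\sum_b\E[|R_b|^2+|R_b^*|^2]\prec t^{-2\nu_*-\alpha}$.
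\end{enumerate}
\end{prop}

The last ingredient is observation~(III). Let $\omega_k(s):=e^{-s}\sum_{j<k}s^j/j!$. This cutoff decays exponentially and equals $1+O(s^k)$ near $0$.

\begin{prop}[Extrapolation to infinite time]\label{prop:ren}
Let $0<\e\le1$ and $K\ge1$. For every large enough $k$, and then for all small enough $\la>0$, the limit $V(\la)$ exists $\bP_0$-almost surely and is deterministic. Moreover, for $0<\mu\le\la^{2+\e}$,
\[|V(\la)-V_\mu(\la)|\le\mu^K,\qquad V_\mu(\la):=c(0,\la)+\int_0^\infty\omega_k(\mu t)\,\partial_tc(t,\la)\,dt.\]
\end{prop}

\section{Proof of the representation formulas and of the main estimates}

\subsection{Proof of Lemma~\ref{lem:heat}: Heat kernel}
By Lemmas~\ref{lem:geo} and~\ref{lem:hom}, we may assume that $r_*$, the distance to $\Cc$, and the diameters of finite clusters are at most $t^\delta/10$ in the region considered.

\step1 Deterministic bounds: for $|\la|\le2$ and $0\le\zeta\le1$,
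\begin{equation}\label{det}
\sum_y|p_s(x,y)|\le e^{C(\im\la)^2s},\qquad|p_s(x,y)|\le e^{-\zeta|x-y|+C(\zeta^2+|\la|^2)s},
\end{equation}
and $\|L^jP_s\|_{\ell^2\to\ell^2}\lesssim\br s^{-j}$ if $|\la|^2s\lesssim1$.

The first bound holds because $|e^{\la\ell\cdot z}|-\re e^{\la\ell\cdot z}\lesssim(\im\la)^2$ for $|z|=1$. For a bounded $\zeta$-Lipschitz function $\varphi$, the quadratic form of $-e^\varphi Le^{-\varphi}$ is
\[\sum_ba_b\big(\nabla_b\bar f+O((\zeta+|\la|)|f|)\big)\big(\nabla_bf+O(\zeta|f|)\big).\]
Its real part is at least $-C(\zeta^2+|\la|^2)\|f\|_2^2$, which gives the second bound by Davies' argument. For $\varphi=0$, the same expression shows that $C|\la|^2-L$ has its numerical range in a sector of half-angle $\pi/4$. As $L$ is also bounded, the third bound follows.

\step2 Lipschitz estimate: for $1\le R\le2\sqrt t$ and all $f$,
\begin{equation}\label{lip}
|\nabla f|(x):=\max_{y\in\Cc\cap B_{t^\delta}(x)}|f(y)-f(x)|\prec\sup_{\Cc\cap B_{R+t^\delta}(x)}\big(R^{-1}|f|+R|Lf|\big).
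\end{equation}
The same holds for $L^*$.

This is trivial if $R\le t^{C\delta}$. Consider first $\la=0$. Let $f_i$ be the harmonic replacement of $f$ in $\Cc\cap B_{r_i}(x)$, for $i\ge1$ and $r_i:=2^{-i}R\ge2t^\delta$. Since $p_s^0(y,z)^2\le p_s^0(y,y)p_s^0(z,z)$, Lemma~\ref{lem:hom}(c) shows that the mean exit time of this ball is $O(r_i^2)$. Hence $|f-f_i|\lesssim r_i^2\sup|L_0f|$. We apply Lemma~\ref{lem:hom}(b) with $r=t^\delta$ to $f_1$ and to each $f_{i+1}-f_i$, bound the last difference $f-f_i$ by its supremum, and sum. This proves~\eqref{lip} for $L_0$.

In general $|(L-L_0)f|\lesssim|\la||\nabla f|$. We use the previous case with the radius $t^{-C'\delta}R$, where $C'$ is so large that the additional term is at most $t^{-\delta}\sup|\nabla f|$. After $\lceil1/\delta\rceil$ iterations this term is at most $2t^{-1}\sup|f|$, and~\eqref{lip} follows. For the transpose we use $L^*=e^{2\la\ell\cdot x}Le^{-2\la\ell\cdot x}$ and the radius $t^{-\delta}R$, on which the weight varies by a bounded factor.

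\step3 Proof of (i).

By~\eqref{det} with $\zeta=\br s^{-1/2}$, the kernel and its derivatives are negligible for $|x-y|\ge t^{3\delta}\br s^{1/2}$. Let $\tau:=\min(s/3,t^{1-8\delta})$. Girsanov's formula expresses $P_\tau f(x)$ as the expectation of $Z_\la f(X_\tau)$ under the unbiased walk, where
\[Z_\la:=\exp\Big(\la\ell\cdot(X_\tau-x)-\int_0^\tau(\pi_\la-\pi_0)(X_r)\,dr\Big),\qquad|Z_\la|^2\le e^{C|\la|^2\tau}Z_{2\re\la}.\]
The variable $Z_{2\re\la}$ has mean one. The Cauchy--Schwarz inequality and Lemma~\ref{lem:hom}(c) thus give $\|p_\tau(x,\cdot)\|_2\prec\br\tau^{-d/4}$. The same holds for $p_\tau(\cdot,x)$, because $p_\tau(y,x)=e^{2\la\ell\cdot(x-y)}p_\tau(x,y)$ and the weight is bounded where the kernel is not negligible.

By Step~1, the kernel of $P_\tau(L^jP_\tau)P_\tau$ is therefore $O_\prec(\br s^{-j-d/2})$. Composing on the left with $P_{s-3\tau}$ and using the first bound in~\eqref{det}, we obtain (i) for $k=0$. The case $k=1$ follows from~\eqref{lip} with $R=\br s^{1/2}$.

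\step4 Spatial averages and proof of (ii).

Let $F$ be $m$, or one of the two stationary fields whose expectations appear in Lemma~\ref{lem:hom}(a). We claim that its average on a cube as in (ii) is $\E[F]+O_\prec(t^{-1/16})$.

Let $l:=t^{1/16}$. Define $F^l(x)$ by making two replacements in $F(x)$. The factor $m(x)$ becomes the indicator that $x$ is connected to the complement of $B_l(x)$, and $\psi$ becomes the harmonic replacement $\psi^l$ of the identity map in $B_l(x)$. The first replacement has no effect, by our assumption on finite clusters. The maximum principle gives $|\psi^l-\psi|\prec1$, so that $|\nabla(\psi^l-\psi)|(x)\prec l^{-1}$ by Step~2. Thus $|F-F^l|\prec l^{-1}$. The field $F^l$ is $O_\prec(1)$ and has range of dependence $O(l)$. Its average on a cube of side at least $l^2$ is then within $O_\prec(l^{-d/2})$ of its mean, which proves the claim.

\step5 Proof of (iii).

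Let $\Lambda:=t^{1/(16(d+4))}$ and $|\xi|\le\Lambda t^{-1/2}$. Set $f(y):=e^{i\xi\cdot(\psi(y)-\psi(x))}$. Since $L_0\psi=0$, Taylor's formula gives $Lf=-(G+O_\prec(\Lambda^3t^{-3/2}))f$, where
\[G(y):=\sum_{z\sim y}a_{yz}\Big(\tfrac12\big(\xi\cdot(\psi(z)-\psi(y))\big)^2-i\la\,\ell\cdot(z-y)\ \xi\cdot(\psi(z)-\psi(y))\Big).\]
By Lemma~\ref{lem:hom}(a), the field $m(G-\bar G)$ is centered for $\bar G:=D(|\xi|^2-2i\la\ell\cdot\xi)$.

For $s\ge t^{1/2}$, item (i) shows that $p_s(x,\cdot)f$ oscillates by $O_\prec(t^{-1/8}s^{-d/2})$ on the part of $\Cc$ in a cube of side $t^{1/8}$. With Step~4, this yields
\[|(\partial_s+\bar G)P_sf(x)|\prec\Lambda^3t^{-1-\frac1{16}}.\]
For $s\le t^{1/2}$ the left-hand side is $O_\prec(\Lambda^3t^{-1})$. As $|e^{-s\bar G}|\lesssim1$ under~\eqref{range}, and $|\phi|\prec1$, integration gives
\[\sum_zp_t(x,z)e^{i\xi\cdot(z-x)}=e^{-t\bar G}+O_\prec(\Lambda^3t^{-\frac1{16}}).\]
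The main term is the Fourier transform of $\bar p_t$. Take a Schwartz function of integral one with Fourier support in the unit ball, rescale it to the length $\sqrt t/\Lambda$, and center it at $y$. Its pairings with $p_t(x,\cdot)$ and $\bar p_t(\cdot-x)$ differ by $O_\prec(\Lambda^{d+3}t^{-d/2-1/16})=O_\prec(\Lambda^{-1}t^{-d/2})$. By (i) and (ii), these pairings are $\theta p_t(x,y)$ and $\bar p_t(y-x)$, up to the same error. This is the first claim.

For the gradient, let $h:=\bar p_t(x-\cdot)$ and consider
\[f:=\theta p_t(\cdot,x)-h(y)-\nabla h(y)\cdot(\psi-\psi(y)).\]
On the ball of radius $R=t^{(1-\alpha)/2}$ around $y$, the first claim gives $|f|\prec t^{-d/2-\alpha}$, and (i) gives $|Lf|\prec t^{-d/2-1}$. Then~\eqref{lip} yields the formula for $\nabla_bp_t(\cdot,x)$, with $\alpha/2$ in place of $\alpha$. The other formula follows from the same argument for $z\mapsto e^{-2\la\ell\cdot(z-y)}p_t(x,z)$, which also solves $\partial_t=L$.\qed

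\subsection{Proof of Lemma~\ref{lem:rep}: Representation formulas}
The functions $\Delta_bU$ and $\Delta_bW$ vanish at time $0$ and satisfy
\[(\partial_s-L)\Delta_bU=(L-L')U'+\beta\la\,\Delta_b\pi_\la,\qquad(\partial_s-L^*)\Delta_bW=(L^*-L'^*)W'.\]
The right-hand sides are supported on the ends of $b$, and Duhamel's formula gives (a).

In case (b), only the end $y$ contributes, since $p_s(x,\cdot)$ and $p_s(\cdot,x)$ are supported in $\Cc$. The bond $b$ is the only open bond leaving $\Fc$ in the primed environment. When we sum over $\Fc$, the inner bonds cancel, and we find
\[\sum_{z\in\Fc}e^{2\la\ell\cdot(z-y)}L'U'(z)=(L-L')U'(y),\qquad\sum_{z\in\Fc}L'^*W'(z)=(L^*-L'^*)W'(y).\]
It remains to insert $L'U'=u'-\beta\la\pi_\la'$ and $L'^*W'=w'$.\qed

\subsection{Proof of Proposition~\ref{prop:est}: Main estimates}
The primed environment has the same law as the original one, so every estimate applies to both.

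\step1 Proof of (i).

For $\frac12\le\nu\le\nu_*$, let $(H_\nu)$ be the statement that $|u(s)-c(s)|+|w(s)|\prec\br s^{-\nu}$ on $\Cc$ for all $s\le t$. Lemma~\ref{lem:heat}(i) gives $(H_{1/2})$, in view of
\[u(s,x)=\sum_y\partial_sp_s(x,y)\,\eta\cdot(y-x)+\beta\la P_s\pi_\la(x),\qquad w(s,x)=-t^{\frac12}\sum_ba_b\nabla_b^\la1\,\nabla_bp_s(\cdot,x).\]
Assume $(H_\nu)$. We write $u(s)=c(\frac s2)+P_{s/2}(u-c)(\frac s2)$ and $w(s)=P_{s/2}^*w(\frac s2)$, and apply $\nabla$, $L$, or $L^*$. The same lemma gives
\begin{equation}\label{grad}
|\nabla u|+|\nabla w|+|\nabla^\la w|\prec\br s^{-\nu-\frac12},\qquad|\partial_su|+|\partial_sw|\prec\br s^{-\nu-1}.
\end{equation}
By integration, $|\nabla U|+|\nabla^\la W|\prec1$. Recall also that $|u(s)|\prec\br s^{-1/2}$ and $|\Fc|\prec1$. Therefore each term in Lemma~\ref{lem:rep} has the form $A*B$, where, for $j=0,1$,
\begin{equation}\label{AB}
|\partial_r^jA(r)|\prec\br r^{-j-\frac{d+k}2}\chi_r(x-y),\qquad|B(r)|\prec\br r^{\frac{k-1}2},\qquad|\partial_rB(r)|\prec\br r^{\frac k2-1-\nu}.
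\end{equation}
Here $k=1$ if $A$ is a gradient of the kernel, and $k=0$ otherwise. The corresponding term of $\Delta_bu(s,x)$ or $\Delta_bw(s,x)$ is
\begin{equation}\label{split}
\partial_s(A*B)=A(\tfrac s2)B(\tfrac s2)+\int_0^{s/2}\partial A(s-r)B(r)\,dr+\int_{s/2}^sA(s-r)\,\partial B(r)\,dr.
\end{equation}
We insert~\eqref{AB} and take the $\ell^2$ norm over $b$. The first two terms give $\br s^{-\nu_*}$. Since $d\ge2$, the third gives
\begin{equation}\label{third}
\br s^{\frac k2-1-\nu}\int_0^{s/2}\br r^{-\frac k2-\frac d4}dr\prec\br s^{-\nu-\frac12}.
\end{equation}

In case (b), $\Delta_bI_s$ and $\Delta_bI_s^*$ also contain a sum over $\Fc\cap\square_s$. It is $O_\prec(|\square_s|^{-1}\br s^{-\nu})$ and occurs only for $b$ within distance $t^\delta$ of $\square_s$. Its $\ell^2$ norm is thus $O_\prec(\br s^{-\nu-1/4})$. As $I_s$ and $I_s^*$ are centered, Lemma~\ref{lem:ES} yields
\[|I_s|+|I_s^*|\prec\br s^{-\nu_*}+\br s^{-\nu-\frac14}.\]
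For $s\ge t^{16\delta}$, the density of $\Cc$ in $\square_s$ is at least $t^{-C\delta}$, and by~\eqref{grad} the functions $u$ and $w$ oscillate by $O_\prec(\br s^{-\nu-1/4})$ on $\Cc\cap\square_s$. For smaller $s$ there is nothing to prove. By stationarity, $(H_\nu)$ therefore holds with $\min(\nu+\frac14,\nu_*)$ in place of $\nu$. After $d$ iterations we obtain (i).

\step2 Stabilization: for $t^{1/2}\le s\le t$ and $b$ with both ends in $\Cc$,
\begin{equation}\label{stab}
\nabla_bU(s)=\eta\cdot\nabla_b\psi+O_\prec(t^{-\frac14}),\qquad\nabla_b^\la W(s)=-2\la t^{\frac12}\,\ell\cdot\nabla_b\psi+O_\prec(t^{-\frac14}).
\end{equation}

By~\eqref{grad} with $\nu=\nu_*\ge1$, it suffices to consider $s=t^{1/2}$. Set $\widetilde W:=t^{1/2}(1-2\la\ell\cdot\phi)$. We have $L\psi=O_\prec(|\la|)$. Also $L^*1=-2\la L_0(\ell\cdot x)+O(|\la|^3)$, so that $L_0\psi=0$ implies $L^*\widetilde W=O_\prec(t^{-1/2})$.

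Hence $U-\eta\cdot\psi$ and $W-\widetilde W$ solve the heat equations for $L$ and $L^*$, with initial data $O_\prec(1)$ and sources $O_\prec(t^{-1/2})$. By Lemma~\ref{lem:heat}(i), their gradients, twisted in the second case, are $O_\prec(s^{-1/2}+t^{-1/2}s^{1/2})$. Finally $\nabla_b^\la\widetilde W=-2\la t^{1/2}\ell\cdot\nabla_b\psi+O_\prec(t^{-1/2})$, and~\eqref{stab} follows.

\step3 Proof of (ii).

Let $\rho:=t^{-1/2}W(s)$. Integrating (i) in time gives $\rho=1+O_\prec(t^{-1/2})$. By stationarity,
\[\theta c(s)=\E[m\rho g]=-\sum_{k=1}^d\eta_k\,\E\big[m(0)\,a_{0e_k}\nabla^\la_{(0,e_k)}\rho\big]+\beta\la\,\E[m\rho\pi_\la].\]
By~\eqref{stab} and Lemma~\ref{lem:hom}(a), this is $2\la\bar a\,\eta\cdot\ell+\beta\la\theta_1+O_\prec(t^{-3/4})$.

\step4 Proof of (iii).

We return to Step~1 with $s=t$ and $\nu=\nu_*$. The term estimated in~\eqref{third} and the sums over $\Fc\cap\square_t$ are admissible errors. For $t^{3/4}\le r\le t$, every factor $B$ satisfies
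\[B(r)=B_\infty+O_\prec(t^{\frac{k-1}2-\frac14}),\]
with the following values of $B_\infty$.
\begin{itemize}
\item For $k=1$, it is given by~\eqref{stab} in the primed environment, times $-(a_b-a_b')$.
\item For the two terms with $k=0$ in case (a), it is $\beta\la(a_b-a_b')$. Their sum is $\la N^b$.
\item For $U$ in case (b), items (i) and (ii) give $B_\infty=\gamma\la|\Fc|-\beta\la(\sum_\Fc\pi_0'+a_b')=\la N^b$.
\item For $W$ in case (b), item (i) gives $B_\infty=0$.
\end{itemize}
Times $r\le t^{3/4}$ contribute $O_\prec(t^{-\frac{d+1}2-\frac18})\chi_t$ to~\eqref{split}, by~\eqref{AB}. The first two terms of~\eqref{split} thus add up to $A(t)B_\infty$, with an error of that size.

We now insert Lemma~\ref{lem:heat}(iii) for $A(t)$ and average over $x\in\square_t$. The density of $\Cc$ cancels the factor $\theta^{-1}$, by Lemma~\ref{lem:heat}(ii), and we may replace $x$ by $0$ in $\bar p_t$. This gives the stated main terms, with errors $O_\prec(t^{-\frac{d+1}2-\alpha})\chi_t(y)$, whose $\ell^2$ norm is $O_\prec(t^{-\nu_*-\alpha})$. In case (b) we have $T^b=0$, and both sides change sign when the environments are exchanged. This covers the remaining configuration.\qed

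\subsection{Proof of Proposition~\ref{prop:ren}: Extrapolation to infinite time}
Here $\la>0$ is real. Each estimate holds for all $\e\in(0,1]$ and $K\ge1$, provided that $\la$ is small enough in terms of them. By symmetry we assume $\ell_1\ge\ell_k\ge0$ for all $k$, and we call $\ell\cdot x$ the height of $x$.

We construct the walk from a Poisson process of attempts. A step $z$ is attempted at rate $e^{\la\ell\cdot z}$, and it is accepted with probability equal to the conductance of the bond. There are at most $Ct$ attempts before time $t$, except with probability $e^{-t}$.

\step1 Ballisticity: for $t\ge\la^{-2-\e}$,
\begin{equation}\label{ball}
\bP_0\big[\ell\cdot X_t\le\la t^{1-\e/6}\big]\le t^{-K}.
\end{equation}

Let $l:=C_K\log t$. By Lemma~\ref{lem:geo}, outside an event of probability $t^{-K-1}$, both $|[z]-z|$ and the length of $\Gamma_z$ are at most $l$ for all $z\in B_{3Ct}$. For $f$ supported in $\Cc\cap B_{Ct}$, set $F(z):=f([z])\mathbf 1_{z\in B_{2Ct}}$. The triangle inequality gives
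\[\big\|e^{\la\ell\cdot z}(F(z+e_1)-F(z))\big\|_2\ge(1-e^{-\la\ell_1})\|e^{\la\ell\cdot z}F\|_2.\]
We expand each increment along $\Gamma_z$. A given bond is used by $O(l^d)$ of these paths, so
\[\sum_xe^{2\la\ell\cdot x}f(x)^2\lesssim\la^{-2}l^{d+1}e^{C\la l}\sum_{b=(x,y)}a_be^{\la\ell\cdot(x+y)}|\nabla_bf|^2.\]
For small $\la$, the principal Dirichlet eigenvalue of $-L$ in $\Cc\cap B_{Ct}$ is therefore at least $2\la^2t^{-\e/6}$. By reversibility with respect to $e^{2\la\ell\cdot x}$, the killed kernel from $0$ to $y$ is at most $\exp(\la\ell\cdot y-2\la^2t^{1-\e/6})$. We sum over $y$ and use $\la^2t\ge t^{\e/3}$ to get~\eqref{ball}. In particular, $\ell\cdot X_t\to\infty$ almost surely on $\{0\in\Cc\}$.

\step2 Renewal structure.

A \emph{record time} is either $0$ or a time at which the height strictly exceeds all its earlier values. At each record time, the walk being at $x$, draw an independent uniform variable $h\in(0,\ell_1)$ and let
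\[\mathbb H:=\{z:\ell\cdot z\ge\ell\cdot(x+e_1)+h\}.\]
The \emph{trial} started at that time has three requirements: the next attempt is an accepted step $e_1$; the following attempt is an accepted step into $\mathbb H$; and the walk then stays in $\mathbb H$. The trial fails at the first violation, and it succeeds if there is none.

Every bond examined before the record time has an end strictly lower than $x$. Until it fails, the trial only involves $(x,x+e_1)$ and bonds with an end in $\mathbb H$, and none of these has such an end. Given the past of the walk, the shifted trial therefore has the law of the trial at time $0$ under $\bP$. Let $q$ be its probability of success. Success implies $0\in\Cc$, since the walk is recurrent on a finite cluster.

Let $\tau_1<\tau_2<\dots$ be the positive record times whose trials succeed. If a trial succeeds, then an earlier trial succeeds exactly when it has not failed by the start of the later one. Hence the event that a given record time equals $\tau_i$ is the intersection of an event of the past with the success of its trial. We show below that $q>0$, and that the $\tau_i$ are finite under $\bP_0$. As in~\cite{SZ}, the pieces of the path cut at these times are then independent under $\bP_0$. All but the first have the law of $(X_t)_{t\le\tau_1}$ under
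\[\bP_*:=\bP[\,\cdot\,|\,\text{the trial at time $0$ succeeds}].\]

\step3 Let $q_n$ be the probability that the trial at time $0$ reaches the height $\ell_1+h+n$ before failing, so that $q_n\downarrow q$. Then, for $n\ge1$,
\begin{equation}\label{qn}
\la\lesssim q_n\lesssim\la+n^{-1},\qquad\text{and}\qquad q_n-q\le n^{-K}\ \text{ if }n\ge\la^{-1-\e}.
\end{equation}

For bounded functions of $(r,a)$, with $r\in\R$, set $\mathsf D_kf(r,a):=f(r+\ell_k,a(\cdot+e_k))-f(r,a)$ and
\[\Ec(f,f'):=\sum_{k=1}^d\int_\R e^{\la(2r+\ell_k)}\,\E\big[a_{0e_k}\mathsf D_kf\,\mathsf D_kf'\big]\,dr.\]
Let $H(r,a)$ be the quenched probability that $r+\ell\cdot X$ enters $[n,\infty)$ before $(-\infty,0)$. It is harmonic for $0\le r<n$. The shifts in $\mathsf D_k$ preserve $dr\otimes\Pm$, so summation by parts gives
\[\Ec(H,H)=\Ec(f,H)\le\Ec(f,f)\]
whenever $f=0$ for $r<0$ and $f=1$ for $r\ge n$. The choice $f=\mathbf 1_{r\ge0}$ yields
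\[\Ec(H,H)\simeq\sum_k\int_0^{\ell_k}\E\big[a_{0e_k}H(\ell_k-h,a(\cdot+e_k))\big]\,dh\simeq q_n.\]
For the last comparison, note that the bond of the first step of a trial has no end in $\mathbb H$, so this step only contributes a factor $\simeq1$. The choice $f=\min(r_+/\min(n,\la^{-1}),1)$ then gives the upper bound on $q_n$.

For the lower bound, write $H_r(x):=H(r+\ell\cdot x,a(\cdot+x))$. The function $r\mapsto\E[H_r([0])]$ goes from $0$ to $1$, and $\E[H_r([e_1])]$ is its translate by $\ell_1$. Let $\mathcal N_k$ be the number of paths $\Gamma_z$ that contain $(0,e_k)$. Expanding along $\Gamma_0$ and using stationarity, we find
\[\ell_1=\int_\R\E\big[H_r([e_1])-H_r([0])\big]\,dr\le\sum_k\int_{-1}^\infty\E\big[\mathcal N_k|\mathsf D_kH|\big]\,dr\lesssim\la^{-\frac12}\Ec(H,H)^{\frac12}.\]
Here we used that $\E[\mathcal N_k^2]\lesssim1$ by Lemma~\ref{lem:geo}, and that $a_{0e_k}\ge\kappa$ if $\mathcal N_k>0$.

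It remains to bound $q_n-q$. On the corresponding event, the walk reaches the height $n$ and later goes below the height $2$. If $0\notin\Cc$, the probability is exponentially small by Lemma~\ref{lem:geo}. If $0\in\Cc$, a return after time $n^3$ is excluded, up to probability $n^{-K-1}$, by~\eqref{ball} at integer times and the Poisson bound in between. Before time $n^3$ the walk stays in $B_{Cn^3}$, up to a negligible event. Reversibility gives $p_s(y,z)\le e^{\la\ell\cdot(z-y)}$, and each visit to a site lasts a unit time with probability $\gtrsim1$. An early return thus has probability $O(n^Ce^{-\la n})$, and~\eqref{qn} follows.

\step4 Moments: for every fixed $j\ge1$,
\begin{equation}\label{mom}
(\bE_0+\bE_*)\big[(\tau_1+J_{\tau_1})^j\big]\lesssim\la^{-(2+\e)j},\qquad\bE_*[\tau_1]\gtrsim\la^{-2}.
\end{equation}

For a failed trial, let $M-2$ be the largest gain in height before the failure. By~\eqref{qn}, used with $\e/6$,
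\[\bE[M^j;\text{failure}]\lesssim\la\cdot\la^{-(1+\e/6)j}.\]
Consider the trial at the first positive record time. After each failure, consider the trial started when the gain in height first exceeds $M-1$. This is a record time after the failure, and the gain is then at most $M$. On $\{0\in\Cc\}$ all these times are finite. By Step~2, the trials can be realized as part of an i.i.d.\ sequence. Hence $\tau_1<\infty$ and $\ell\cdot X_{\tau_1}\le1+N$ on $\{0\in\Cc\}$, where $N$ is the sum of the values of $M$ before the first success. Conditioning on the first trial gives
\[q\,\bE[N^j]=\sum_{i=1}^j\binom ji\bE[M^i;\text{failure}]\,\bE[N^{j-i}].\]
As $q\gtrsim\la$, induction yields $\bE[N^j]\lesssim\la^{-(1+\e/6)j}$.

If $\tau_1>t$, then $\ell\cdot X_t\le1+N$. By~\eqref{ball} and Markov's inequality with $j$ large, we get $\bP_0[\tau_1>t]\lesssim t^{-K}$ for $t\ge\la^{-2-\e}$. The same holds for $J_{\tau_1}/C$. Passing to $\bP_*$ costs a factor $q^{-1}\lesssim t$, and the first bound in~\eqref{mom} follows.

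For the second bound, note that a trial which completes its first step raises the record by $\ell_1$. At most $n/\ell_1+1$ such trials start below the height $n$, and each succeeds with conditional probability $O(q)=O(\la)$. The law of large numbers thus implies $\bE_*[\ell\cdot X_{\tau_1}]\gtrsim\la^{-1}$. On the other hand, $\bE_*[\ell\cdot X_{\tau_1}]/\bE_*[\tau_1]=\ell\cdot v_0\lesssim\la$, by~\eqref{det} with $\zeta=\la$.

\step5 Conclusion.

The law of large numbers gives $V=\bE_*[Y_{\tau_1}]/\bE_*[\tau_1]$. For $\mu>0$, let
\[F(\mu):=\mu\,\bE_0\Big[\int_0^\infty e^{-\mu t}dY_t\Big]=c(0)+\int_0^\infty e^{-\mu t}\partial_tc(t)\,dt.\]
Summing over the independent pieces, with $\Psi(\mu):=\bE_*[\int_0^{\tau_1}e^{-\mu t}dt]$, we obtain
\[F(\mu)=\mu\,\bE_0\Big[\int_{(0,\tau_1]}e^{-\mu t}dY_t\Big]+\frac{\bE_0[e^{-\mu\tau_1}]}{\Psi(\mu)}\,\bE_*\Big[\int_{(0,\tau_1]}e^{-\mu t}dY_t\Big].\]
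In particular $F(0+)=V$. For $0\le\mu\le\la^{2+3\e}$, the bounds~\eqref{mom} give
\[\Psi\ge\bE_*[\tau_1]-\mu\bE_*[\tau_1^2]\gtrsim\la^{-2},\qquad|\Psi^{(j)}|/\Psi\lesssim\la^{-(2+2\e)j},\qquad|F^{(k)}|\lesssim\la^{-\e-(2+2\e)k}.\]
Now $V_\mu=\sum_{j<k}(-\mu)^jF^{(j)}(\mu)/j!$ is the Taylor polynomial of $F$ at $\mu$, evaluated at $0$. Therefore
\[|V-V_\mu|\lesssim\la^{-\e}(\mu\la^{-2-2\e})^k\le\mu^{k\e/5-1}.\]
We replace $\e$ by $\e/3$ and take $k$ large.\qed

\section{Proof of the main results}

\step1 Proof of Proposition~\ref{prop:tail}.

We may assume that $t$ is large. By Proposition~\ref{prop:est}(i), the functions $u(t)-c(t)$ and $w(t)$ are $O_\prec(t^{-\nu_*})$ and oscillate by $O_\prec(t^{-\nu_*-1/4})$ on $\Cc\cap\square_t$. With Lemma~\ref{lem:heat}(ii), this gives
\[I_tI_t^*=\theta\,|\square_t|^{-1}\sum_{\square_t}m\,(u(t)-c(t))\,w(t)+O_\prec(t^{-2\nu_*-\alpha}).\]
By~\eqref{cov}, the first term has expectation $\theta^2t^{1/2}(\partial_tc)(2t)$.

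We compute $\E[I_tI_t^*]$ by Lemma~\ref{lem:ES} and Proposition~\ref{prop:est}(iii). Since $a^s$ has the law of $a$, the Cauchy--Schwarz inequality bounds the contribution of $R_b$ and $R_b^*$ by $O_\prec(t^{-2\nu_*-\alpha})$. The sum over $y$ is a Riemann sum on the scale $\sqrt t$, and we may replace it by an integral at the same cost. The semigroup property of $\bar p$ then gives
\begin{multline*}
\theta^2(\partial_tc)(2t)=2\la\Big(\sum_{i,j}[e_i\cdot T\eta,e_j\cdot T\ell](\partial_i-2\la\ell_i)\partial_j-\la\sum_j[N,e_j\cdot T\ell]\,\partial_j\Big)\bar p_{2t}(0)\\
+O_\prec(t^{-\frac{d+3}2-\alpha}).
\end{multline*}
We have $\partial_j\bar p_t(0)=\la\ell_j\bar p_t(0)$ and $\partial_i\partial_j\bar p_t(0)=(\la^2\ell_i\ell_j-\frac{\delta_{ij}}{2Dt})\bar p_t(0)$, so the main term is $\theta^2\Phi(2t,\la)$. We fix $\delta$ so small that the loss $t^{C\delta}$ is absorbed by $t^{-\alpha/2}$. The range~\eqref{range} for $2t$ is contained in the one for $t$, and the proposition follows.

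\step2 Proof of the expansion~\eqref{main}.

Let $r:=\partial_tc-\Phi$, and assume $\alpha<\frac12$. We apply Proposition~\ref{prop:ren} with $\e=\delta$, $\mu=\la^{2+\delta}$, and $K,k$ large. For real $\la$ we have $|\partial_tc|\lesssim1$. Up to an error $O(\la^{d+2})$, we may thus replace $\omega_k(\mu t)$ by $1$ for $t\le\la^{-2-\delta/2}$, and by $0$ for $t\ge\la^{-2-2\delta}$. Proposition~\ref{prop:tail} applies up to the latter time, and $\Phi$ is negligible after the former. Hence
\begin{equation}\label{Vexp}
V(\la)=c(1,\la)+\int_1^{\la^{-2}}r(t,\la)\,dt+\int_1^\infty\Phi(t,\la)\,dt+O(\la^{d+1+2\alpha}).
\end{equation}

The first term is entire and odd. So is $r(t,\cdot)=\sum_jr_j(t)\la^j$. The bound of Proposition~\ref{prop:tail} on the disc $|\la|\le t^{-1/2}$ gives, on this disc,
\[|r_j(t)|\lesssim t^{\frac{j-d-3}2-\alpha},\qquad\Big|r(t,\la)-\sum_{j\le d+1}r_j(t)\la^j\Big|\lesssim|\la|^{d+2}t^{-\frac12-\alpha}.\]
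The second term in~\eqref{Vexp} is therefore the odd polynomial $\sum_{j\le d+1}\la^j\int_1^\infty r_j$, up to $O(\la^{d+1+2\alpha})$.

For the third term, we use the expansion of the incomplete Gamma function. Up to an entire function of $y$, the integral $\int_1^\infty t^{-1-s}e^{-yt}dt$ equals $\frac{(-y)^s}{s!}\log\frac1y$ if $s$ is a nonnegative integer, and $\Gamma(-s)y^s$ otherwise. With $y=D\la^2$, we find that, up to even entire functions of $\la$,
\[\int_1^\infty\la^2\,\bar p_t(0)\,dt=\frac{\Lambda_d(\la)}D,\qquad\int_1^\infty\frac{\bar p_t(0)}{2Dt}\,dt=-\frac{\Lambda_d(\la)}{dD}.\]
Consequently, for some odd polynomial $\Pi$ of degree at most $d+1$,
\[V(\la)=\Pi(\la)-\frac{2\la}{\theta\bar a}\Big(\eta\cdot\big(Q_2-\tfrac1dQ_1\big)+\beta S_1-\gamma S_0\Big)\Lambda_d(\la)+O(\la^{d+1+2\alpha}).\]
By~\eqref{Vexp} we also have $V(\la)=c(\la^{-2},\la)+O(\la^{d+1})$. Proposition~\ref{prop:est}(ii) with $s=t=\la^{-2}$ then shows that $\Pi'(0)=\gamma$.

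For $\beta=0$, this is~\eqref{main} with $j=0$. For $\eta=0$ and $\beta=1$, it shows that the jump frequency $\varpi:=\lim J_t/t$ satisfies, for some constants $c_k$,
\[\varpi(\la)=\frac{\theta_1}\theta\Big(1+\sum_{1\le k\le d/2}c_k\la^{2k}-\frac2{\bar a}\Big(\frac{S_1}{\theta_1}-\frac{S_0}\theta\Big)\Lambda_d(\la)+O(\la^{d+2\alpha})\Big).\]
The case $j=1$ follows from $v_1=v_0/\varpi$.

\step3 Proof that $\ell\cdot K_0<0$ in the elliptic case, for $\ell=e_1$.

Here $\Cc=\Z^d$, so $S_0=0$. Let $\varrho\in(0,1/a_b]$ be the effective resistance between the ends of $b$. Adding to $\psi$ a suitable multiple of the bounded dipole potential of $b$ produces a function that is harmonic in the primed environment. By Lemma~\ref{lem:hom}(b), sublinear harmonic functions are constant, so this function is $\psi'$ up to a constant. This gives
\[\nabla_b\psi'=z\,\nabla_b\psi,\qquad z:=\big(1+(a_b'-a_b)\varrho\big)^{-1}>0.\]
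Write $G_i:=\nabla_b\psi_i$, so that $T_{ij}=(a_b-a_b')zG_iG_j$, and let a tilde refer to $a^s$. By symmetry under permutations of the axes,
\begin{align*}
e_1\cdot\big(Q_2-\tfrac1dQ_1\big)&=\frac{d-1}{2d}\big([T_{11},T_{11}]+[T_{22},T_{22}]-2[T_{21},T_{21}]\big)\\
&=\frac{d-1}{4d}\sum_{b=(0,e_k)}\int_0^1\E\big[(a_b-a_b')^2z\tilde z\,(G_1\tilde G_1-G_2\tilde G_2)^2\big]\,ds.
\end{align*}
Suppose that this vanishes, and take $b=(0,e_1)$. As $a_b$ is not deterministic, $\E[G_1\tilde G_1]=\E[G_2\tilde G_2]$ for almost every $s$. Both sides are continuous on $[0,1]$, by approximation of $G_i$ in $L^2$ with local functions. At $s=1$ they equal $\E[\E[G_i|a_b]^2]$. For $i=1$ this is at least $\E[G_1]^2=1$. For $i=2$ it is $0$, by the reflection $x_2\mapsto-x_2$. This contradiction completes the proof of Theorem~\ref{th:main}.

\step4 Proof of Corollary~\ref{cor}.

We use Proposition~\ref{prop:ren} with $\e=\frac1{10}$ and $K=2$. By~\eqref{det}, $|\partial_tc|\lesssim e^{C(\im\la)^2t}$. Thus $V_\mu$ is holomorphic and $O(\mu^{-1})$ for $|\re\la|\le1$ and $|\im\la|\le\sqrt\mu/C'$, with $C'$ large. For small real $\la$, Cauchy's estimate gives $|\partial_\la^nV_\mu|\lesssim\mu^{-1-n/2}$.

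Fix a small $\la_1>0$, and set $\mu_i:=2^{-i}\la_1^{21/10}$. On $[\la_1,2\la_1]$ we have the interpolation inequality
\[\|f'\|_\infty\lesssim h^{-1}\|f\|_\infty+h^{n-1}\|f^{(n)}\|_\infty,\qquad0<h\le\la_1.\]
Choose $n=26$ and $h=\mu_i^{3/5}$. For $f=V_{\mu_i}-V_{\mu_{i+1}}=O(\mu_i^2)$, this gives $\|f'\|_\infty\lesssim\mu_i$, which is summable. For $i=0$ and $f=V_{\mu_0}-\gamma\la$, which is $O(\la_1^2)$ by Step~2, it gives $\|f'\|_\infty\lesssim\la_1^{1/2}$.

Hence $V$ is of class $C^1$ for small $\la>0$, and $V'(\la)\to\gamma$ as $\la\downarrow0$. This means that $v_0'\to\sigma_0^2\ell$ and $(\la\varpi)'\to\theta_1/\theta$. Since $\varpi\to\theta_1/\theta$, we get $\la\varpi'\to0$, and therefore $v_1'=(v_0/\varpi)'\to\sigma_1^2\ell$. As $v_j(0)=0$ and $\sigma_j^2>0$, the corollary follows.\qed

\end{document}
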